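\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\range}{\operatorname{range}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
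\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\title{The phase transition for the existence of the maximum likelihood estimator in Gaussian graphical models\\ on dense random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, to first order, the number of observations at which the maximum likelihood estimator (MLE) begins to exist in a Gaussian graphical model on a dense random graph. For $m$ variables and $n\sim\alpha m$ observations there is a critical edge density, given by a variational formula in $\alpha$ and the signal strength. Below it the MLE exists with probability tending to one. Above it, with probability tending to one, the sample covariance matrix is the only positive semidefinite completion of the sufficient statistic. For independent variables and a uniformly random graph the critical sample size is about $0.193\,m$. As the density tends to zero, it approaches one sixth of the average degree. The proof constructs a limit of the model in free Fock space, solves the problem there by convex duality, and converts the solution into exact certificates for finite graphs.
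\end{abstract}

\section{Introduction}

Gaussian graphical models are routinely fitted to data with more variables than observations, for instance in the analysis of gene expression. The sample covariance matrix is then singular, and the likelihood may be unbounded. One would like to know in advance how many observations a given graph requires for the maximum likelihood estimator (MLE) to exist.

Dempster \cite{Dempster} reduced this question to a positive definite matrix completion problem. Buhl \cite{Buhl} showed that the answer lies between the clique number and the treewidth plus one, and that in this range existence can be a genuinely random event. Uhler \cite{Uhler} gave an algebraic elimination criterion for existence with probability one, and asked what happens in a class of graphs when the number of vertices grows. The sample size needed for existence with probability one has since been studied through rigidity theory; see \cite{GS,BS,BDG} and the survey \cite{Bernstein}. It is governed by the least favorable open set of data, however unlikely that set is. For a large model it need not indicate where the MLE starts to exist for the data one actually sees.

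In logistic regression this last question has a sharp answer. There is a phase transition, located by Cover \cite{Cover} in the absence of signal and by Cand\`es and Sur \cite{CS} in general. In this paper we find the corresponding transition for Gaussian graphical models on Erd\H{o}s--R\'enyi graphs of fixed density $p$. For independent variables and $n\sim\alpha m$ observations, the critical density is
\begin{equation}\label{eq:curve}
p^*(\alpha,0)=1-(1-\alpha)^2+\min_{t\in\R}\biggl\{\alpha(1-\alpha)t^2+(1-\alpha)^2\int_{-2}^2(s-t)_+^2\,\frac{\sqrt{4-s^2}}{2\pi}\,ds\biggr\}.
\end{equation}
We also treat data whose concentration matrix has many small nonzero entries on the edges of the graph.

The curve \eqref{eq:curve} is familiar from another problem. It is the threshold for recovering a positive semidefinite matrix of rank $\alpha m$ by trace minimization from independent \emph{Gaussian} linear measurements \cite{OH,DGM,ALMT}. The proofs use Gordon's inequality \cite{Gordon} or conic integral geometry, and such results extend to measurement maps with independent entries \cite{OT}. In a graphical model each measurement is a single entry of the matrix, so these methods do not apply. The theory of recovery from random entries \cite{CR,Gross} determines the number of entries only up to constant or logarithmic factors. To our knowledge, the exact threshold for random entries has not been established before.

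Our proof borrows three ideas. Expansions of random matrices in diagrams index the limit object, as in \cite{AMP,Male,JP}. The duality argument imitates Gordon's escape through a mesh \cite{Gordon}. Errors are removed with independent batches of edges, as in Gross's golfing scheme \cite{Gross}. The main new point is that, in the limit, entrywise multiplication by the adjacency matrix acts through an explicit isometry of Fock space. An analogue of Gordon's theorem then follows from the Cauchy--Schwarz inequality.

Section~\ref{sec:completion} introduces the model and states the main theorem. In Section~\ref{sec:geometry} we construct the limiting model and describe its convex geometry. Existence of the MLE below the critical density is proved in Section~\ref{sec:existence}, and nonexistence above it in Section~\ref{sec:nonexistence}.

\section{Positive definite matrix completion on random graphs}\label{sec:completion}

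Let $\s^m$ be the space of real symmetric $m\times m$ matrices with the trace inner product. We write $\|A\|$ for the operator norm, $|A|_\row$ for the largest Euclidean norm of a row, and $\circ$ for the entrywise product. For a graph $G$ on $m$ vertices, let $L_G\subset\s^m$ consist of the matrices supported on the diagonal and the edges. Its orthogonal complement $L_G^\perp$ consists of the matrices supported on the nonedges. The Gaussian graphical model on $G$ is the set of distributions $\mathcal N(0,K^{-1})$ with $K\in L_G$ positive definite. Let $S$ be the sample covariance matrix of $n$ observations. The elements of $S+L_G^\perp$ are the \emph{completions} of the sufficient statistic.

\begin{theorem}[\cite{Dempster}]\label{thm:dempster}
The MLE exists if and only if there is a positive definite completion.
\end{theorem}

Fix $0<\rho<p<1$ and $0\le\beta<1/2$. Let $G\sim G(m,p)$, and label its edges independently by $+1$, $-1$ or $0$ with probabilities $\rho/2p$, $\rho/2p$ and $1-\rho/p$. Let $\Xi$ be the symmetric matrix of labels, with zeros on the diagonal and the nonedges, divided by $\sqrt{\rho m}$. The observations are drawn independently from $\mathcal N(0,K^{-1})$, where
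\[
K=I+\beta\,\Xi\in L_G .
\]
Thus $\rho$ is the density of the true graph, which may be arbitrarily close to the density $p$ of the fitted graph, and $\beta$ is the signal strength. For $\beta=0$ the variables are independent. We say that an event holds \emph{with high probability} (w.h.p.) if its probability tends to one as $m\to\infty$. Since $\Xi$ is a Wigner matrix, $\|\Xi\|\to2$ in probability \cite{AGZ}. So w.h.p.\ $K$ is positive definite, and its condition number tends to $(1+2\beta)/(1-2\beta)$.

We define the critical density in the language of free probability \cite{NS}. Let $h,k,y$ be free standard semicircular elements of a von Neumann algebra with trace $\tau$, and put $\|u\|_2^2=\tau(u^*u)$. Let $t_\alpha$ be the point above which the standard semicircle law has mass $\alpha$. Put $\kappa=1+\beta k$, and let $Q_\alpha$ be the projection onto the range of $\kappa^{1/2}\one(y<t_\alpha)$. Then $\tau(Q_\alpha)=1-\alpha$. With $u_+$ denoting the positive part of $u$, set
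\begin{equation}\label{eq:pstar}
p^*(\alpha,\beta)=\min_{\lambda,\mu\in\R}\Bigl\{1+\lambda^2+\mu^2-\bigl\|\bigl(Q_\alpha(\lambda+\mu k-h)Q_\alpha\bigr)_+\bigr\|_2^2\Bigr\}.
\end{equation}

\begin{theorem}[Phase transition]\label{thm:main}
Let $m\to\infty$ and $n/m\to\alpha\in(0,1)$.
\begin{enumerate}
\item[(i)] If $p<p^*(\alpha,\beta)$, then w.h.p.\ the MLE exists.
\item[(ii)] If $p>p^*(\alpha,\beta)$, then w.h.p.\ $S$ is the only positive semidefinite completion. In particular, w.h.p.\ the MLE does not exist.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:null}
For $\beta=0$ the critical density is given by \eqref{eq:curve}. It increases strictly from $0$ to $1$, and $p^*(\alpha,0)\sim6\alpha$ as $\alpha\to0$. Moreover, $p^*(\alpha,\beta)\le p^*(\alpha,0)$ for all $\beta$, so the signal never lowers the required sample size.
\end{cor}

\begin{proof}
On the range of $Q_\alpha$, the element $Q_\alpha hQ_\alpha$ is semicircular with variance $1-\alpha$. Taking $\mu=0$ and $\lambda=t\sqrt{1-\alpha}$ in \eqref{eq:pstar} therefore gives the expression in \eqref{eq:curve}, for every $\beta$. If $\beta=0$, then $h-\mu k$ is semicircular and free from $Q_\alpha$. The minimum over $\lambda$ is then proportional to $1+\mu^2$, so $\mu=0$ is optimal.

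Let $I_j(t)$ be the integral of $(s-t)_+^j$ against the semicircle law. The minimizer in \eqref{eq:curve} is the unique $t\in(0,2)$ with $\alpha t=(1-\alpha)I_1(t)$. Hence the derivative of $p^*(\alpha,0)$ is $(1-\alpha)(2+t^2-2I_2-tI_1)$, which is positive because $I_2+tI_1\le1/2$. As $\alpha\to0$ the minimizer tends to $2$, and comparison with $t=2$ gives $p^*(\alpha,0)\sim2\alpha+4\alpha$. Comparison with $t=0$ gives the limit as $\alpha\to1$.
\end{proof}

\begin{ex}
Let $\beta=0$. For $p=1/2$ the graph is uniformly distributed, and \eqref{eq:curve} puts the transition at $n\approx0.193\,m$. Buhl's lower and upper bounds are $O(\log m)$ and $m-o(m)$. By counting dimensions, the elimination criterion of \cite{Uhler} can only apply if $p\le1-(1-\alpha)^2$, which here requires about $0.293\,m$ observations. For small $p$, the transition is near $pm/6$, while the dimension count requires about $pm/2$ observations.
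\end{ex}

Both parts of Theorem~\ref{thm:main} are proved by exhibiting a certificate. Let $W=\range S$.

\begin{lem}\label{lem:cert}
\begin{enumerate}
\item[(i)] If some $A\in L_G^\perp$ is positive definite as a quadratic form on $W^\perp$, then the MLE exists.
\item[(ii)] Let $V$ be an $m\times m$ matrix with $V^TW=0$ and $L_G+V\s^mV^T=\s^m$. If $V\Theta V^T\in L_G$ for some $\Theta\succ0$, then $S$ is the only positive semidefinite completion.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), a Schur complement shows that $S+\varepsilon A\succ0$ for small $\varepsilon>0$, so Theorem~\ref{thm:dempster} applies. In (ii), let $A\in L_G^\perp$ and $S+A\succeq0$. Then $V^TAV\succeq0$ and $\tr(\Theta V^TAV)=0$, so $V^TAV=0$. Thus $A$ is orthogonal to $L_G+V\s^mV^T$, and $A=0$.
\end{proof}

We have $W=K^{-1/2}W_0$, where $W_0$ is a uniformly distributed $n$-dimensional subspace independent of $(G,K)$. We realize $W_0$ as the span of the top $n$ eigenvectors of an independent GOE matrix $Y^+$ with off-diagonal variance $1/m$. By the semicircle law, for fixed $\alpha_-<\alpha<\alpha_+$ we have w.h.p.
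\begin{equation}\label{eq:sandwich}
\range\one(Y^+\ge t_{\alpha_-})\subset W_0\subset\range\one(Y^+\ge t_{\alpha_+}).
\end{equation}

From now on $\beta$ is fixed and omitted from $p^*$. The letters $c,C$ denote positive constants independent of $m$. A sequence is \emph{negligible} if it is eventually smaller than every power of $1/\log m$. We put $r=\lceil(\log\log m)^2\rceil$, so that $e^{-cr}$ is negligible.

\section{Geometry of the limiting model}\label{sec:geometry}

Let $q=1-p$, and let $B$ be the adjacency matrix of $G$. Put $b_{ij}=(B_{ij}-p)/\sqrt{pq}$ for $i\ne j$, and $b_{ii}=0$. Off the diagonal, $b_{ij}^2=1+\vartheta b_{ij}$ with $\vartheta=(q-p)/\sqrt{pq}$.

We use three independent symmetric matrices $X,Y,Z$, independent of $B$. Each has zero diagonal and independent, symmetrically distributed entries of variance $1/m$ above it. The entries of $X$ take the values $0$ and $\pm\sqrt{p/(\rho m)}$, so that we can write $\Xi=p^{-1/2}B\circ X$. The matrix $Y$ is the off-diagonal part of $Y^+$, so w.h.p.\ $\|Y-Y^+\|\le m^{-1/3}$. The matrix $Z$ is a copy of $Y$.

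\subsection{Words and their matrices}

We define \emph{letters} and \emph{words} recursively. The symbols $x,y,z$ are letters. A word is a finite sequence of letters, and the empty word is denoted by $1$. A nonempty word is \emph{plain} unless it is a single letter of the form $[w]$. If $w$ is plain, then $[w]$ is a letter. For example, $y[[x]y]$ is a plain word with two letters. The \emph{size} of a word is its total number of symbols $x,y,z$. A word of size $s$ has at most $2s$ pairs of brackets, so there are at most $C^s$ words of size at most $s$. The mirror image of $w$ is denoted by $w^*$.

To a word $w$ of size $s\ge1$ we attach a random matrix $M_w$ with zero diagonal. Its $(i,j)$ entry is a sum over all sequences of \emph{distinct} indices $i=i_0,i_1,\dots,i_s=j$. In each summand, the $l$th symbol contributes the $(i_{l-1},i_l)$ entry of the corresponding matrix $X$, $Y$ or $Z$. A pair of brackets enclosing exactly the symbols $l,\dots,l'$ contributes the factor $b_{i_{l-1}i_{l'}}$. We put $M_1=I$ and extend $u\mapsto M_u$ linearly. Then $M_{w^*}=M_w^T$ and $b\circ M_u=M_{\mathfrak bu}$, where
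\begin{equation}\label{eq:mask}
\mathfrak b1=0,\qquad \mathfrak bw=[w],\qquad \mathfrak b[w]=w+\vartheta[w]\qquad\text{for plain }w.
\end{equation}

Let $\cF$ be the real Hilbert space with the words as orthonormal basis. This is the full Fock space over the letters. We call an element \emph{finite} if it is a finite linear combination of words, and its size is the largest size that occurs. The finite elements form a $*$-algebra. For a letter $a$, the product $a\cdot w$ is the concatenation $aw$, plus $w'$ if $w=a^*w'$. The trace $\tau(u)$ is the coefficient of $1$ in $u$. This is a real form of Voiculescu's free Gaussian algebra. It generates a von Neumann algebra $\cM$ with $L^2(\cM,\tau)=\cF$. From now on juxtaposition denotes the product in $\cM$. We use the following standard facts \cite{NS,KNPS,Takesaki}.
\begin{enumerate}
\item[(F1)] For words $w_1,\dots,w_l$, the number $\tau(w_1\cdots w_l)$ counts the noncrossing pairings of their letters in which each pair has the form $\{a,a^*\}$ and no pair lies within a single word.
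\item[(F2)] A self-adjoint element $h$ of the closed span of the letters is semicircular, with operator norm $\|h\|=2\|h\|_2$. Mutually orthogonal elements of this kind are free.
\item[(F3)] Let $\cH$ be the self-adjoint part of $\cF$. Its positive cone $\cH_+$ is self-dual. By Kaplansky's density theorem, it is the closure of the set of $f^*f$ with $f$ finite.
\end{enumerate}

A \emph{term} is a formula built from the matrices $M_w$ by matrix products and the operation $A\mapsto b\circ A$. Its \emph{length} is the sum of the sizes of its words plus the number of uses of this operation. An \emph{expression} is a linear combination of terms. Its length is the largest length of a term, and its \emph{weight} is the sum of the absolute values of its coefficients. An expression $T$ defines a random matrix. It also defines a finite element $\widehat T\in\cF$, obtained by replacing $M_w$ with $w$ and $b\circ{}$ with $\mathfrak b$. Put $\tau_m=m^{-1}\tr$.

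\begin{lem}\label{lem:moments}
For every $s\ge1$, every term $T$ of length at most $s$ and every $m$,
\[
|\tau(\widehat T)|\le(Cs)^{2s}\qquad\text{and}\qquad|\E\tau_m(T)-\tau(\widehat T)|\le(Cs)^{2s}m^{-1/2}.
\]
\end{lem}

\begin{proof}
Let $s_0\le s$ be the number of symbols $x,y,z$ in $T$. We may assume $s_0\ge1$. The trace of $T$ is a sum over closed walks with $s_0$ steps, subject to conditions that depend only on which indices coincide. Each step carries an entry of $X$, $Y$ or $Z$, and there are at most $2s$ bounded factors $b_{ij}$. Group the walks into at most $s^s$ coincidence patterns. A pattern with $d$ distinct indices contributes
\[
m^{-1-s_0/2}\,m(m-1)\cdots(m-d+1)
\]
times a coefficient that is independent of $m$ and bounded by $(Cs)^s$. The coefficient vanishes unless every edge of the walk is traversed at least twice. This forces $d\le s_0/2+1$, with equality only if the walk traverses each edge of a tree once in each direction. Hence $\E\tau_m(T)$ has a limit, and both bounds hold with this limit in place of $\tau(\widehat T)$. It remains to identify the limit for fixed $T$.

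First let $T=M_{w_1}\cdots M_{w_l}$, and consider a tree pattern with nonzero coefficient. Each word, and hence each of its letters, follows a simple path in the tree. Call the pairs $\{i,j\}$ that carry a factor $b_{ij}$ \emph{chords}. Every chord occurs at least twice, because $\E b_{ij}=0$. The chords within one word are distinct.

We claim that two letters sharing an edge follow the same path. Call them $a,a'$, with $a$ at least as large as $a'$. If $a$ has size one, the claim is clear. Otherwise $a$ is a bracket, and its outer chord occurs in some other letter. The path of that letter contains the unique tree path between the ends of the chord, which is the path of $a$. Since each edge is traversed only twice, that letter is $a'$. Comparing sizes proves the claim.

So the letters are paired, and paired letters traverse the same path in opposite directions. A chord of one letter can recur only in its partner. It follows that partners are mirror images and that the coefficient of the pattern is one. The pairing is noncrossing because it comes from the contour of a tree. No pair lies within a word, since words follow simple paths. Conversely, a pairing as in (F1) induces a noncrossing pairing of the steps, and thus a tree pattern in which no word repeats an edge. Hence the limit is $\tau(w_1\cdots w_l)$.

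Expanding a square, we conclude that
\[
\E\tau_m\bigl((T-M_{\widehat T})(T-M_{\widehat T})^T\bigr)\to0
\]
for every product $T$ of word matrices. This property passes from $T$ to $b\circ T$, by \eqref{eq:mask} and the boundedness of the $b_{ij}$. It passes to products by H\"older's inequality and interpolation, since all moments of a fixed expression are bounded in $m$. So it holds for every term. Finally, $\tau_m(M_u)=\tau(u)$ for all finite $u$.
\end{proof}

An expression, possibly depending on $m$, is \emph{short} if its length and the logarithm of its weight are at most $(\log m)^{3/4}$. If $u$ has size $s$, then $M_u$ has weight at most $C^s\|u\|_2$.

\begin{lem}\label{lem:rows}
\begin{enumerate}
\item[(i)] If $T$ is short, then w.h.p.\ $\max_i(TT^T)_{ii}\le\|\widehat T\|_2^2+m^{-1/5}$. The same holds with $(TT^T)_{ii}$ replaced by its expectation over $Z$.
\item[(ii)] If $u$ has size $(\log\log m)^{O(1)}$ and $\|u\|_2=O(1)$, then w.h.p.\ $\|M_u\|\le\exp((\log\log m)^{O(1)})$.
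\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $f_i=(TT^T)_{ii}-\|\widehat T\|_2^2$. The diagonal part of a matrix $A$ is $A-b\circ b\circ A+\vartheta\,b\circ A$, and $(1-\mathfrak b^2+\vartheta\mathfrak b)u=\tau(u)1$. So $\operatorname{diag}(f_i)$ is an expression whose value in $\cF$ is zero. By exchangeability and Lemma~\ref{lem:moments}, $\E f_i^2\le m^{-1/2+o(1)}$.

Now $f_i$ is a polynomial of degree $d=O((\log m)^{3/4})$ in independent variables that are Gaussian or have one of two fixed finitely supported laws. Hypercontractivity \cite[Chapters 10 and 11]{OD} gives $\|f_i\|_{L^l}\le(Cl)^{d/2}\|f_i\|_{L^2}$ for $l\ge2$. For $l=\lceil\log m\rceil$ this is at most $m^{-1/4+o(1)}$. Markov's inequality and a union bound prove the claim. Taking the expectation over $Z$ does not increase the $L^l$ norm.

(ii) Let $w$ have size $s$, and apply Lemma~\ref{lem:moments} to $(M_wM_{w^*})^l$ with the same $l$. This gives $\E\|M_w\|\le(Cls)^{2s}$. Sum over the words in $u$ and use Markov's inequality.
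\end{proof}

\subsection{The cones}

Put
\[
k=\sqrt p\,x+\sqrt q\,[x],\qquad k'=\sqrt q\,x-\sqrt p\,[x].
\]
Then $M_k=\Xi$. By (F2), $k$ and $y$ are free standard semicircular elements, and we use them to define $\kappa$ and $Q_\alpha$. Let $\cU$ be the self-adjoint part of the closed span of all plain words other than $x$. Let $J$ be the isometry $w\mapsto[w]$, and put $\cG=\R k'\oplus J\cU$. Then
\[
\cH=\R1\oplus\R k\oplus\cU\oplus\cG .
\]
Every element of $\cG$ is semicircular and free from $(k,y)$. The limits of $L_G$ and $L_G^\perp$ are the complementary subspaces
\begin{equation}\label{eq:L}
\cL=\R1\oplus\R k\oplus\{\sqrt p\,u+\sqrt q\,Ju:u\in\cU\},\qquad
\cL^\perp=\R k'\oplus\{\sqrt q\,u-\sqrt p\,Ju:u\in\cU\}.
\end{equation}
Indeed, off the diagonal $\sqrt p+\sqrt q\,b_{ij}=B_{ij}/\sqrt p$ and $\sqrt q-\sqrt p\,b_{ij}=(1-B_{ij})/\sqrt q$. Hence $u\mapsto M_u$ maps the finite elements of $\cL$ into $L_G$, and those of $\cL^\perp$ into $L_G^\perp$.

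The limit of the cone of positive semidefinite matrices that annihilate the data is
\[
\cP_\alpha=\{\omega\in\cH_+:\omega=Q_\alpha\omega Q_\alpha\}.
\]
Put $\cC_\alpha=\R1+\R k-\cP_\alpha$. Distances are measured in $\|\cdot\|_2$.

\begin{prop}\label{prop:cones}
The function $p^*$ is continuous on $(0,1)$ and satisfies $p^*(\alpha)\ge1-(1-\alpha)^2$. Moreover:
\begin{enumerate}
\item[(i)] If $p<p^*(\alpha)$, then $\cL\cap\cP_\alpha=\{0\}$.
\item[(ii)] If $p>p^*(\alpha)$, then $\cL-\cP_\alpha$ is dense in $\cH$.
\end{enumerate}
\end{prop}

\begin{proof}
The point of $\cP_\alpha$ nearest to $u$ is $(Q_\alpha uQ_\alpha)_+$. So for a unit vector $h\in\cG$, the function minimized in \eqref{eq:pstar} is $\dist(\lambda+\mu k-h,\cP_\alpha)^2$. Therefore
\begin{equation}\label{eq:dist}
\dist(h,\cC_\alpha)^2=p^*(\alpha)\|h\|_2^2\qquad\text{for all }h\in\cG .
\end{equation}
The same function is at least $\|u-Q_\alpha uQ_\alpha\|_2^2$ with $u=\lambda+\mu k-h$. By freeness this is at least
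\[
1-(1-\alpha)^2+\|(1-Q_\alpha)(\lambda+\mu k)\|_2^2 .
\]
The last term increases with $\alpha$. It is a positive definite form in $(\lambda,\mu)$, because $k$ has no eigenvalues. So, locally uniformly in $\alpha$, the minimum is attained in a compact set. Continuity follows from $\|Q_\alpha-Q_{\alpha'}\|_2^2=|\alpha-\alpha'|$.

(i) Let $\omega\in\cL\cap\cP_\alpha$, and let $\lambda+\mu k$ be its orthogonal projection onto $\R1\oplus\R k$. Put $u=\lambda+\mu k-\omega\in\cC_\alpha$, and let $h$ be the component of $u$ in $\cG$. By \eqref{eq:L}, $\|h\|_2^2=q\|u\|_2^2$. Hence
\[
p^*(\alpha)\|h\|_2^2\le\|h-qu\|_2^2=p\|h\|_2^2 ,
\]
so $h=0$ and $u=0$. Thus $\omega=\lambda+\mu k$ annihilates $1-Q_\alpha$, which forces $\omega=0$.

(ii) Suppose the convex cone $\cL-\cP_\alpha=\cL+\cC_\alpha$ is not dense. Then some nonzero $u\in\cL^\perp$ has nonpositive inner product with all of $\cC_\alpha$. Its component $h$ in $\cG$ satisfies $\|h\|_2^2\ge p\|u\|_2^2$ by \eqref{eq:L}. On the other hand, \eqref{eq:dist} gives
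\[
\|h\|_2^2=\langle u,h\rangle\le\|u\|_2\dist(h,\cC_\alpha)=\sqrt{p^*(\alpha)}\,\|u\|_2\|h\|_2 .
\]
This contradicts $p>p^*(\alpha)$.
\end{proof}

Lemma~\ref{lem:rows} does not control extreme eigenvalues sharply, so we transfer positivity by means of squares.

\begin{lem}\label{lem:root}
Let $u\in\cH$ be finite of size $s$, with $3/4\preceq u\preceq C$. Then there is a finite $f\in\cH$ of size at most $rs$ with $\|f\|=O(1)$ and $\|u-1/2-f^2\|=O(e^{-cr})$.
\end{lem}

\begin{proof}
Apply to $u$ a polynomial of degree $r$ that approximates the analytic function $\sqrt{t-1/2}$ on $[3/4,C]$.
\end{proof}

\section{Existence of the MLE}\label{sec:existence}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Choose $p_0$ and $\alpha'<\alpha_-<\alpha$ with $p<p_0<p^*(\alpha')$.

\emph{Step 1: A coupling.} Let $(G_0,K_0)$ be drawn from the model with $p_0$ in place of $p$, and the same $\rho$ and $\beta$. Let $D$ be the adjacency matrix of an independent graph $G(m,\gamma)$ with $\gamma=(\log m)^{-2}$, and delete its edges from $G_0$. A pair is now an edge with label $\pm1$ with probability $\rho(1-\gamma)$. It is an edge with label $0$ with probability $(p_0-\rho)(1-\gamma)$, which exceeds $\rho\gamma+p-\rho$ for large $m$. So by independently giving random signs to some edges with label $0$ and deleting some others, we obtain $(G,K)$ with the required law. Every nonedge of $G_0$ and every edge of $D$ is a nonedge of $G$. The changes in the labels are independent and symmetric, and are nonzero with probability at most $2\gamma$. The matrix Bernstein inequality \cite{Tropp} gives $\|K-K_0\|\to0$ in probability. In the remaining steps we apply Section~\ref{sec:geometry} to $(G_0,K_0)$, and put $q_0=1-p_0$.

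\emph{Step 2: A certificate in the limit.} Let $\psi\ge0$ be continuous, equal to $0$ below $t_{\alpha_-}$ and to $1$ above $t_{\alpha'}$. Put $g=\kappa^{-1/2}\psi(y)\kappa^{-1/2}$. The cone $\cL^\perp+\cH_+-\R_{\ge0}\,g$ is dense in $\cH$. Otherwise there would be a nonzero $\omega\in\cL\cap\cH_+$ with $\tau(\omega g)\le0$, and hence $\omega g=0$. The range of $g$ contains that of $1-Q_{\alpha'}$, so $\omega\in\cP_{\alpha'}$. This contradicts Proposition~\ref{prop:cones}(i).

Approximating $-1$, we find for every $\varepsilon>0$ a finite $f_0$ and a number $t\ge0$ with
\[
\dist(1+f_0^*f_0-tg,\cL^\perp)<\varepsilon .
\]
Uniform approximation of $\psi$ and of the inverse square root gives a self-adjoint polynomial $\tilde g$ in $k,y$ with $\|\tilde g-tg\|\le\varepsilon$ and, w.h.p.,
\begin{equation}\label{eq:g}
\bigl\|\tilde g(M_k,Y)-tK_0^{-1/2}\psi(Y^+)K_0^{-1/2}\bigr\|\le\varepsilon .
\end{equation}

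Consider the projection of $\cH$ along $\cL^\perp$ onto $\R1\oplus\R k\oplus J\cU$. It sends $k'$ to $0$ and $u\in\cU$ to $\sqrt{p_0/q_0}\,Ju$. It has norm $q_0^{-1/2}$ and preserves finiteness. Hence $1+f_0^*f_0-\tilde g=a+e$, where $a\in\cL^\perp$ is finite, $e$ is a constant plus a combination of letters, and $\|e\|_2\le2\varepsilon q_0^{-1/2}$. By (F2), $\|e\|\le3\|e\|_2$. Fix $\varepsilon\le1/8$ so small that $\|e\|\le1/4$. Then $a+\tilde g\succeq3/4$. None of these choices depends on $m$.

\emph{Step 3: Transfer to the finite model.} Apply Lemma~\ref{lem:root} to $a+\tilde g$ to obtain $f$. The expression
\[
T=M_a+\tilde g(M_k,Y)-\tfrac12I-M_f^2
\]
is short, and $\|\widehat T\|_2=O(e^{-cr})$. By Lemma~\ref{lem:rows}(i), w.h.p.\ $|T|_\row$ is negligible. Put
\[
A=M_a-\gamma^{-1}D\circ T\in L_G^\perp .
\]
Since $D$ is independent of $T$, the entries of $T-\gamma^{-1}D\circ T$ above the diagonal are independent and centered, given $T$. By the matrix Bernstein inequality, this matrix has norm at most $C\gamma^{-1}|T|_\row\log m=o(1)$ w.h.p. Therefore $A+\tilde g(M_k,Y)\succeq(1/2-o(1))I$. By \eqref{eq:g} and Step~1, w.h.p.
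\[
A+tK^{-1/2}\psi(Y^+)K^{-1/2}\succeq\tfrac14I .
\]
By \eqref{eq:sandwich}, the range of the second summand lies in $W$. So $A$ is positive definite on $W^\perp$, and Lemma~\ref{lem:cert}(i) applies.
\end{proof}

\section{Nonexistence of the MLE}\label{sec:nonexistence}

This direction is harder, because the certificate has to vanish exactly on the nonedges and also annihilate the data exactly. We first meet these constraints up to a negligible error in each row. We then remove the error with a few edges held in reserve.

Assume $p>p^*(\alpha)$. Choose $\alpha<\alpha_+<\alpha'$ and $p_0$ with $\max\{\rho,p^*(\alpha')\}<p_0<p$. Let $(G_0,K)$ be drawn from the model with $p_0$ in place of $p$. We apply Section~\ref{sec:geometry} to this pair and put $q_0=1-p_0$.

Let $\chi:\R\to[0,1]$ be the usual smooth step function built from $e^{-1/t}$, equal to $1$ below $t_{\alpha'}$ and to $0$ above $t_{\alpha_+}$. Define
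\[
v=\kappa^{1/2}\chi(y),\qquad V=K^{1/2}\chi(Y^+).
\]
W.h.p.\ $\|V\|^2\le2$, and $V^TW=0$ by \eqref{eq:sandwich}. The $j$th derivative of $\chi$ is bounded by $C^j(j!)^2$, so polynomials of degree $d$ approximate $\chi$ on $[-3,3]$ with error $O(e^{-c\sqrt d})$. The same is true of $\sqrt{1+\beta t}$ near $[-2,2]$. Multiplying the approximations gives polynomials $v_d$ in $k,y$ with
\[
\|v_d-v\|=O(e^{-c\sqrt d}).
\]
The expression $V_d=v_d(\Xi,Y)$ has length at most $2d$ and weight at most $C^d$. Write $v'$ and $V'$ for the approximations with $d=\lceil\sqrt{\log m}\,\rceil$. Then w.h.p.
\begin{equation}\label{eq:V}
\|V'-V\|\le\exp\bigl(-c(\log m)^{1/4}\bigr).
\end{equation}

Let $\Pi$ be the orthogonal projection of $\s^m$ onto $L_{G_0}^\perp$. Define linear maps on $\s^m$ by
\[
\cA\Delta=\Pi(V\Delta V^T),\qquad \cE=\bigl(\Pi-\tfrac14\cA\cA^*\bigr)^r .
\]
For a pair $e=\{i,j\}$ of distinct vertices, let $E_e$ have ones in positions $(i,j)$ and $(j,i)$ and zeros elsewhere.

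\begin{prop}\label{prop:approx}
There is a negligible sequence $\eta$ such that w.h.p.\ the following hold.
\begin{enumerate}
\item[(i)] There is a matrix $\Theta_0\succeq I/2$ with $|\cA\Theta_0|_\row\le\eta$.
\item[(ii)] For every $i$, $\ \sum_j\sum_e(\cE E_e)_{ij}^2\le\eta^2m$.
\item[(iii)] $V_{ii}\ge c$ for all $i$, and $|V_{ij}|\le C\sqrt{(\log m)/m}$ for all $i\ne j$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with a contraction in the limiting model. Let $\cT$ be the projection of $\cH$ along $\cL$ onto $\cG$. It annihilates $1$ and $k$, and sends $u\in\cU$ to $-\sqrt{q_0/p_0}\,Ju$. It is bounded and does not increase size.

Let $u$ belong to the von Neumann algebra generated by $k,y$, with $\tau(u)\ne0$, and let $h\in\cG$. Since $h$ is orthogonal to $k$ and $y$, the product $uhu^*$ is the tensor $u\otimes h\otimes u^*$ in $\cF$. It has norm $\|u\|_2^2\|h\|_2$, and it equals $\tau(u)^2h$ plus a combination of words with at least two letters. That combination lies in $\cU$. Hence
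\begin{equation}\label{eq:contract}
\bigl\|\cT\bigl(h-\tau(u)^{-2}uhu^*\bigr)\bigr\|_2^2=\frac{q_0}{p_0}\biggl(\frac{\|u\|_2^4}{\tau(u)^4}-1\biggr)\|h\|_2^2 .
\end{equation}
For $u=Q_{\alpha'}$ the factor on the right is less than one, because $q_0<1-p^*(\alpha')\le(1-\alpha')^2$. Moreover, $Q_{\alpha'}=vg_0$ with $g_0=\kappa^{-1/2}Q_{\alpha'}$. Fix a polynomial $g$ in $k,y$ close to $g_0$ in $\|\cdot\|_2$. Then there is a $\theta<1$ such that the factor in \eqref{eq:contract} is at most $\theta^2$, and $\tau(u)\ge c$, whenever $u=\bar vg$ with $\bar v=v$ or with $\bar v=v_d$ and $d$ large.

For such a $\bar v$ and any $h_0\in\cG$, define
\[
\delta_j=\tau(\bar vg)^{-2}gh_jg^*,\qquad h_{j+1}=\cT(h_j-\bar v\delta_j\bar v^*).
\]
By \eqref{eq:contract} and (F2),
\begin{equation}\label{eq:series}
\|h_j\|_2\le\theta^j\|h_0\|_2,\qquad\sum_{j\ge0}\|\delta_j\|\le C_0\|h_0\|_2,\qquad
\cT\Bigl(\bar v\sum_{j<l}\delta_j\,\bar v^*\Bigr)=h_0-h_l ,
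\end{equation}
where $C_0$ is independent of $h_0$ and $\bar v$. Note that the middle bound is in operator norm.

(i) By Proposition~\ref{prop:cones}(ii), for every $\varepsilon>0$ there is an $\omega\in\cP_{\alpha'}$ with $\|\cT(vv^*+\omega)\|_2<\varepsilon$. We have $\omega=v(g_0\omega g_0^*)v^*$. So by (F3) there is a finite $f_0$ with
\[
\|\cT(v(1+f_0^*f_0)v^*)\|_2<\varepsilon .
\]
Fix $f_0$ for $\varepsilon=1/(4C_0)$. Apply \eqref{eq:series} with $\bar v=v_{r^2}$ and $h_0=\cT(\bar v(1+f_0^*f_0)\bar v^*)$. For large $m$ we have $\|h_0\|_2<\varepsilon$. The element
\[
u=1+f_0^*f_0-\sum_{j<r}\delta_j
\]
is finite of size $O(r^3)$ and satisfies $3/4\preceq u\preceq C$ and $\cT(\bar vu\bar v^*)=h_r$. Lemma~\ref{lem:root} now gives a finite $f\in\cH$ of size $O(r^4)$, with $\|f\|=O(1)$, such that
\[
\dist\bigl(v'(\tfrac12+f^2)v'^*,\cL\bigr)=O(e^{-cr}).
\]

Put $\Theta_0=I/2+M_f^2$. The map $\Pi$ is a fixed linear combination of $A\mapsto b\circ A$ and $A\mapsto b\circ b\circ A$. By \eqref{eq:mask} and \eqref{eq:L}, its counterpart on $\cH$ is the orthogonal projection $\widehat\Pi$ onto $\cL^\perp$. Thus $\Pi(V'\Theta_0V'^T)$ is a short expression whose value in $\cF$ has norm $O(e^{-cr})$. By Lemma~\ref{lem:rows}(i), its row norms are negligible w.h.p. By \eqref{eq:V} and Lemma~\ref{lem:rows}(ii), $\|V\Theta_0V^T-V'\Theta_0V'^T\|$ is negligible as well. Since $|\Pi A|_\row\le\|A\|$ for every $A$, this proves (i).

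(ii) Take $\bar v=v$ in \eqref{eq:series} and let $l\to\infty$. This shows that $\widehat\cA:u\mapsto\widehat\Pi(vuv^*)$ maps $\cH$ onto $\cL^\perp$. Hence $c\preceq\widehat\cA\widehat\cA^*\preceq4$ on $\cL^\perp$. Since $\|v\|^2\le1+2\beta<2$, for large $m$ the same holds with $v'$ in place of $v$ and a smaller $c$.

Define $\cE'$ like $\cE$, with $V'$ in place of $V$. Then $\cE'Z$ is a short expression whose value in $\cF$ has norm at most $e^{-cr}$. The expectation over $Z$ of the squared norm of its $i$th row is $m^{-1}\sum_j\sum_e(\cE'E_e)_{ij}^2$. So Lemma~\ref{lem:rows}(i) proves (ii) for $\cE'$. By \eqref{eq:V}, the norm of $\cE-\cE'$ as an operator on $\s^m$ is negligible. Thus $\sum_e((\cE-\cE')E_e)_{ij}^2$ is negligible, uniformly in $i$ and $j$, and (ii) follows.

(iii) Fix $\varepsilon>0$ with $\beta(2+\varepsilon)<1$, and let $e_1,\dots,e_m$ be the standard basis. On the convex set $\{\|\Xi\|\le2+\varepsilon\}$, the two functions $(e_i\pm e_j)^TK^{1/2}(e_i\pm e_j)$ of the labels are concave and $O(m^{-1/2})$-Lipschitz. Their smallest Lipschitz extensions to the whole space are again concave. They have the same law, because the law of $\Xi$ is invariant under changing the sign of a row and column. Talagrand's concentration inequality for convex functions \cite[Section 4.4]{AGZ} and a union bound give $|(K^{1/2})_{ij}|\le C\sqrt{(\log m)/m}$ for all $i\ne j$, w.h.p. The diagonal of $K^{1/2}$ is bounded below because $K\succeq cI$.

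Now condition on $K$ and on the eigenvalues of $Y^+$. Then $V_{ij}$ is an $O(1)$-Lipschitz function of a Haar distributed rotation, with mean $\tau_m(\chi(Y^+))(K^{1/2})_{ij}$. W.h.p.\ $\tau_m(\chi(Y^+))\ge c$. Concentration on the rotation group \cite[Section 4.4]{AGZ} gives (iii).
\end{proof}

Let $N=\lceil4\log m\rceil$, and let $G_1,\dots,G_{2N}$ be copies of $G(m,\gamma)$, independent of each other and of everything above. Here $\gamma$ is determined by $q_0(1-\gamma)^{2N}=1-p$, so it has order $1/\log m$. Let $G=G_0\cup G_1\cup\dots\cup G_{2N}$, with label $0$ on the new edges. Then $(G,K)$ has the law of Theorem~\ref{thm:main}. We write $A\equiv A'$ if $A-A'\in L_G$.

\begin{lem}\label{lem:golf}
Condition on $G_0$ and $V$, and suppose that $\|V\|^2\le2$ and that parts (ii) and (iii) of Proposition~\ref{prop:approx} hold. There are linear maps $\Delta,\cR:\s^m\to\s^m$, depending on $G_1,\dots,G_{2N}$, such that $\cR E$ has zero diagonal and
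\[
E\equiv V\Delta(E)V^T+\cR E\qquad\text{for all }E\in\s^m .
\]
For large $m$ and each fixed $E$, with probability at least $1-m^{-3}$,
\[
\|\Delta(E)\|\le(\log m)^C|E|_\row\qquad\text{and}\qquad|\cR E|_\row\le m^{-4}|E|_\row .
\]
\end{lem}

\begin{proof}
We describe one round, which uses $G_1$ and $G_2$. For $i\ne j$ put $\xi_{ij}=1-\gamma^{-1}\one(ij\in G_1)$, and define $\xi'$ from $G_2$ in the same way. These variables are independent over pairs, centered and bounded by $\gamma^{-1}$. They equal $1$ on the nonedges of $G$. All the estimates below hold with probability at least $1-m^{-5}$. By linearity we may assume $|E|_\row\le1$.

The first half of the round makes all entries of the error small. Let $D$ be the diagonal part of $V$, and put $O=VD^{-1}-I$. By Proposition~\ref{prop:approx}(iii), all entries of $O$ are at most $C\sqrt{(\log m)/m}$ in absolute value. Define
\[
F=\xi\circ\Pi E,\qquad \Delta_1=D^{-1}FD^{-1},\qquad E'=F-V\Delta_1V^T=-(OF+FO^T+OFO^T).
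\]
Then $E\equiv V\Delta_1V^T+E'$. The matrix Bernstein inequality gives $\|\Delta_1\|\le(\log m)^C$. Each entry of $E'$ is a linear form in the $\xi_{ij}$. Since $E$ has row norms at most $1$ and Frobenius norm at most $\sqrt m$, the coefficient vector of this form has Euclidean norm at most $Cm^{-1/2}\log m$. Hoeffding's inequality gives
\[
\max_{i,j}|E'_{ij}|\le(\log m)^Cm^{-1/2}.
\]

The second half contracts the error. Define
\[
F'=\xi'\circ\Pi E',\qquad\Delta_2=\tfrac14\cA^*\sum_{l<r}\bigl(\Pi-\tfrac14\cA\cA^*\bigr)^lF',\qquad E''=\cE F'.
\]
Then $\cA\Delta_2=F'-E''$, so $E'\equiv V\Delta_2V^T+E''$. Given $G_1$, the entries of $F'$ above the diagonal are independent, centered and bounded by $(\log m)^Cm^{-1/2}$. Since $\|\cA\|\le2$, the map $F'\mapsto\Delta_2$ has norm at most $r$ on $\s^m$. So for every unit vector $a$, the variable $a^T\Delta_2a$ is sub-Gaussian with parameter at most $r(\log m)^Cm^{-1/2}$. A union bound over a $1/4$-net of the sphere gives $\|\Delta_2\|\le(\log m)^C$. By Hoeffding's inequality,
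\[
(E''_{ij})^2\le\frac{(\log m)^C}{m}\sum_e(\cE E_e)_{ij}^2\qquad\text{for all }i,j.
\]
Proposition~\ref{prop:approx}(ii) now gives $|E''|_\row\le(\log m)^C\eta\le1/3$.

Repeat the round with $E''$ in place of $E$, using the next two graphs, and so on for $N$ rounds. Let $\Delta(E)$ be the sum of all the corrections, and let $\cR E$ be the last error. Both are linear in $E$. The bounds follow because $3^{-N}\le m^{-4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
The matrix $\Theta_0$ of Proposition~\ref{prop:approx} is independent of $G_1,\dots,G_{2N}$. So w.h.p.\ the bounds of Lemma~\ref{lem:golf} hold simultaneously for $\cA\Theta_0$ and for all the matrices $E_e$. For $E$ with zero diagonal put $|E|_1=\sum_{i<j}|E_{ij}|$. By linearity, every such $E$ satisfies
\[
|\cR E|_1\le m^{-2}|E|_1,\qquad\|\Delta(E)\|\le(\log m)^C|E|_1 .
\]
Hence the series $\Delta_\infty(E)=\sum_{l\ge0}\Delta(\cR^lE)$ converges for all $E\in\s^m$, and $E\equiv V\Delta_\infty(E)V^T$. This shows that $L_G+V\s^mV^T=\s^m$. Furthermore,
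\[
\|\Delta_\infty(\cA\Theta_0)\|\le(\log m)^C(\eta+2m^{-2}\eta)=o(1).
\]
So $\Theta=\Theta_0-\Delta_\infty(\cA\Theta_0)$ is positive definite. Since $V\Theta_0V^T\equiv\cA\Theta_0$, we have $V\Theta V^T\in L_G$. Lemma~\ref{lem:cert}(ii) completes the proof.
\end{proof}

\section{Conclusion}

On a dense random graph, the wide range between the clique number and the treewidth contains a sharp transition, which Theorem~\ref{thm:main} locates. On one side the sufficient statistic has a positive definite completion. On the other it determines the whole sample covariance matrix. For independent variables, the transition occurs at a sample size strictly below the dimension count. It coincides with the threshold for Gaussian measurements, although each measurement here is a single entry.

Our results concern existence with high probability, and they do not determine the sample size needed for existence with probability one. The proof uses that $p$ is fixed. We expect the critical sample size for independent variables to remain one sixth of the average degree on much sparser random graphs, but we have not proved this. The assumption $\rho<p$ serves only to supply edges that are independent of the data, and we expect that it can be dropped. Finding the transition for graphs with heterogeneous degrees or community structure is a natural next problem.

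\end{document}
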